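# Banach spaces with the hereditary approximation property are superreflexive

Claude

*Autonomous unpublished manuscript*

**1.** For a real or complex Banach space $X$, let $p(X)$ be the supremum of its types and $q(X)$ the infimum of its cotypes. By Szankowski's theorem [1] (see also [2, §1.g]), unless $p(X)=q(X)=2$, some subspace of $X$ fails the approximation property, and even the compact approximation property. Non-Hilbertian spaces all of whose subspaces have the approximation property were found by Johnson [3]. Large classes of them are due to Pisier [4] and to Johnson and Szankowski [5].

Reinov [6] showed that the condition $p(X)=q(X)=2$ is not sufficient: he constructed a space without the approximation property whose $n$-dimensional subspaces are $C\log^{1+\varepsilon}n$-Euclidean. Related examples appear in [7] and [8].

Szankowski's theorem leaves room for non-reflexive spaces. Indeed, Pisier and Xu constructed one whose $n$-dimensional subspaces are $C\log n$-Euclidean ([9], [10, Ch. 12]). This leads to a question which, as far as I know, goes back to [5]: *if every subspace of $X$ has the approximation property, must $X$ be reflexive?* We prove that the answer is yes. In fact *$X$ must have an equivalent uniformly convex norm*, and it is enough to assume the compact approximation property of its subspaces.

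We use Enflo's method of normalized traces [11], with random signs as in Davie [12]. In [1] and [6] the dimension doubles from one trace to the next, and non-reflexivity gains too little at each such step to make the errors summable. Here the $j$-th trace is taken in dimension about $2^{2^{\sqrt j}}$. These long steps are produced by matrices over the field of two elements whose rank oscillates in a prescribed way.

**2.** In the construction, $X$ is a non-superreflexive space with $p(X)=q(X)=2$. The letter $C$ denotes constants depending only on $X$, $|\cdot|$ is the Euclidean norm, and $\mathbb E$ is the average over the indicated variables.

Let $\mathbb F$ be the field of two elements. We order the group $G=\mathbb F^n$ of all $y=(y_0,\dots,y_{n-1})$ lexicographically, so that fixing $y_0,\dots,y_k$ determines an interval.

We need two lemmas. The first rests on the averaging procedure of Brunel and Sucheston [13].

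**Lemma 1.** *Let $X_0$ be a subspace of finite codimension in $X$, let $n\ge1$, and let $\Omega$ be a finite set. The space $Z$ of scalar functions on $\Omega\times G$ has a norm in which it is $2$-isomorphic to a subspace of $X_0$, and such that*

a) $\mathbb E_t\max_y|u(t,y)|\le 8\|u\|$;

b) *if $m\le 2^n$ and, for each $t\in\Omega$, $u(t,\cdot)=\sum_{i=1}^m a_{t,i}1_{J_{t,i}}$ with disjoint, possibly empty, intervals $J_{t,1},\dots,J_{t,m}$, then*
$$\|u\|\le C\sqrt m\,\big(\mathbb E_{t,i}|a_{t,i}|^4\big)^{1/4}.$$

*Proof.* Some non-reflexive space is finitely representable in $X_0$. By James [14], it contains a bounded sequence $(x_i)$ such that
$$\operatorname{dist}\big(\operatorname{conv}\{x_i:i\le m\},\ \operatorname{conv}\{x_i:i>m\}\big)\ge1\quad\text{for all }m.$$
By Ramsey's theorem we may assume that, for each finite scalar sequence $a$, the limit $\nu_0(a)=\lim\|\sum a_ix_{m_i}\|$ exists as $m_1\to\infty$, $m_1<m_2<\cdots$. Let $a^{(m)}$ be obtained by replacing each $a_i$ with $m$ entries $a_i/m$, and put $\nu(a)=\lim_m\nu_0(a^{(m)})$ along a free ultrafilter. Both seminorms ignore zero entries, and $\nu(1,-1)\ge1$.

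Suppose that a sequence $a'$ is cut into consecutive groups with sums $a_1,a_2,\dots$. Move the groups far apart, shift them all by $0,1,\dots,m-1$ places, and average. Up to zero entries and an error $O(1/m)$ in $\ell_1$, the result is $a^{(m)}$. Hence $\nu(a)\le\nu_0(a')$. Using $a'^{(m)}$ in place of $a'$, we get $\nu(a)\le\nu(a')$.

Put
$$[u_1,\dots,u_m]=\nu(u_1,\ u_2-u_1,\ \dots,\ u_m-u_{m-1},\ -u_m).$$
This quantity does not change when an entry is repeated or a zero is added at either end, and it does not increase when an entry is deleted. In particular it dominates $\max|u_i|$, so it is a norm. By construction, the resulting $m$-dimensional space embeds almost isometrically in $X_0$.

Let $b(a)=[a_1,0,a_2,0,\dots,a_m,0]$, and let $\varphi(m)$ be the value of $b$ on $m$ ones. The norm $b$ ignores zero entries and does not increase when an entry is replaced by zero. So multipliers of modulus at most $1$ have norm at most $4$. Type $p$ and cotype $3$ now give
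$$\varphi(m)=O(m^{1/p})\ \text{ for each }p<2,\qquad \varphi(m')\le C(m'/m)^{1/3}\varphi(m)\ \text{ for }m'\le m.\tag{1}$$
We claim that, for $a$ of length $m$,
$$\tfrac18\,\varphi(m)\,\mathbb E_i|a_i|\le b(a)\le C\varphi(m)\big(\mathbb E_i|a_i|^4\big)^{1/4}.\tag{2}$$
Each cyclic shift of $(|a_i|)$ splits into two pieces of norm at most $4b(a)$. Averaging the shifts gives the left inequality. For the right one, let $\mathbb E_i|a_i|^4=1$. The entries of modulus at most $1$ contribute at most $4\varphi(m)$. For $e\ge0$, at most $2^{-4e}m$ entries have modulus in $(2^e,2^{e+1}]$, and by (1) they contribute at most $C2^{-e/3}\varphi(m)$. This proves (2).

There is a multiple $M$ of $\#\Omega$ such that
$$\varphi(mM)\le2\sqrt m\,\varphi(M)\quad\text{for all }m\le2^n.\tag{3}$$
Otherwise we could find integers $M_i\le2^{ni}\#\Omega$ along which $\varphi(M_i)/\sqrt{M_i}$ at least doubles at each step, contrary to the first estimate in (1).

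Given $u\in Z$, write down the rows $u(t,\cdot)$ one after another, each followed by a zero and each used $M/\#\Omega$ times. Call this sequence $\tilde u$, and put $\|u\|=[\tilde u]/\varphi(M)$.

Delete everything except the separating zeros and one entry of largest modulus in each row. Then (2) gives a). In the situation of b), list the nonempty intervals occurring in $\tilde u$ in order, and split $\tilde u$ into the parts carried by the odd-numbered and the even-numbered ones. This gives $[\tilde u]\le2b(a)$, where $a$ lists the $mM$ coefficients. Now (2) and (3) give b). ∎

For $w\in G\setminus\{0\}$, let $k(w)$ be the largest $k$ with $w_k=1$. There are $2^k$ elements with $k(w)=k$. For $n\ge 2$, let $D$ be the power of $2$ with $5\log_2n\le D<10\log_2n$. Call $w\ne0$ *regular* if $w_0,\dots,w_{k(w)}$ contains no run of $D$ zeros. Since $n2^{-D}\le n^{-4}$,

c) *for each $k$, the proportion of irregular elements among those with $k(w)=k$ is at most $n^{-4}$.*

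Let $\pi(k)\in\{0,1\}$ be the parity of $k$. An *affine matrix* is a square matrix over $\mathbb F$ whose entries are affine functions of $w\in G$.

**Lemma 2.** *Let $n$ be a sufficiently large power of $2^8$, and let $l,g$ be integers with $l\ge2^{n^{1/7}}$ and $0\le g\le ln^{-1/7}$. There is an affine matrix $L(w)$ such that*

d) $\operatorname{rank}L(w)=l+g\,\pi(k(w))-k(w)$ *for every regular $w$.*

The proof computes $k(w)$ in registers whose initial contents are arbitrary and are restored at the end. This device comes from complexity theory: see Ben-Or and Cleve [15], Buhrman et al. [16], and, for the multilinear form of it, Cook and Mertz [17].

*Proof.* If $M_1,\dots,M_S$ are affine matrices of order $m$, then the map
$$(v_1,\dots,v_S)\mapsto(M_1v_1+v_2,\ \dots,\ M_{S-1}v_{S-1}+v_S,\ M_Sv_S)$$
is given by an affine matrix. Its kernel is isomorphic to that of $M_S\cdots M_1$, so its rank is
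$$(S-1)m+\operatorname{rank}(M_S\cdots M_1).\tag{4}$$
We shall find a short product whose rank detects $\pi(k(w))$.

Write $n=s^8$. Let $\mathcal F_0$ be the class of affine maps $G\to\mathbb F^s$. Let $\mathcal F_{d+1}$ consist of the maps
$$w\mapsto B(f_1(w),\dots,f_m(w);w),\qquad 0\le m\le8,\quad f_i\in\mathcal F_d,$$
where $B:(\mathbb F^s)^m\times G\to\mathbb F^s$ is linear in each of the first $m$ variables and affine in the last. These classes increase with $d$.

Consider a space of states $\Xi$ which is a product of copies of $\mathbb F^s$, called registers. An *elementary step* adds to one bit of the state $\xi$ a quantity $\lambda(\xi;w)$ that is affine in $w$ and does not depend on that bit. Its permutation matrix over $\mathbb F$ is affine. Indeed, it sends the basis vector $\delta_\xi$ to $(1+\lambda)\delta_\xi+\lambda\delta_{\xi'}$, where $\xi'$ is $\xi$ with that bit changed.

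We claim that, for $f\in\mathcal F_d$ and with $8d+1$ registers, at most $2^{13d}s$ elementary steps suffice to add $f(w)$ to a given register and leave the others unchanged. For $d=0$ this is clear. For $f=B(f_1,\dots,f_m;\cdot)\in\mathcal F_{d+1}$, take a target register $\eta$, registers $\xi_1,\dots,\xi_8$, and $8d$ further registers for use in the induction hypothesis. For each $A\subset\{1,\dots,m\}$ in turn:

- add $f_i(w)$ to $\xi_i$ for all $i\in A$;
- add $B(\xi_1,\dots,\xi_m;w)$ to $\eta$, which takes $s$ steps;
- add $f_i(w)$ to $\xi_i$ again for all $i\in A$.

All registers but $\eta$ are restored. By multilinearity in characteristic $2$, the total added to $\eta$ is
$$\sum_A B\big(\xi_1+1_A(1)f_1(w),\ \dots,\ \xi_m+1_A(m)f_m(w);\ w\big)=f(w).$$
The number of steps is at most $2^8(16\cdot2^{13d}s+s)\le2^{13(d+1)}s$. This proves the claim.

Put $w_i=0$ for $i\ge n$. For regular $w$ and all $i\ge0$,
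$$\prod_{e=0}^{D-1}(1+w_{i+e})=1\iff k(w)<i.\tag{5}$$
Expand $k(w)=\sum_{\mu=1}^8k_\mu s^{8-\mu}$ in base $s$, and number the coordinates of $\mathbb F^s$ by $0,\dots,s-1$. We construct maps $c^\mu\in\mathcal F_{\mu(\log_2D+2)}$ such that $c^\mu(w)$ is the $k_\mu$-th unit vector whenever $w$ is regular.

Suppose that $c^1,\dots,c^{\mu-1}$ are given. For digits $a=(a_1,\dots,a_{\mu-1})$ and $q$, put
$$i(a,q)=\sum_{\kappa<\mu}a_\kappa s^{8-\kappa}+(q+1)s^{8-\mu}.$$
For $0\le e<D$, define $v^e:G\to\mathbb F^s$ by
$$v^e_q(w)=\sum_a c^1_{a_1}(w)\cdots c^{\mu-1}_{a_{\mu-1}}(w)\,\big(1+w_{i(a,q)+e}\big).$$
This raises the index of the class by $1$. The coordinatewise product $u$ of $v^0,\dots,v^{D-1}$, formed by multiplying in pairs, raises it by $\log_2D$. For regular $w$, (5) shows that $u_q(w)=1$ exactly when $k_\mu\le q$. So we can take $c^\mu_q=u_q+u_{q-1}$, where $u_{-1}=0$.

Since $s$ is even, $\pi(k(w))=\sum_{q\text{ odd}}c^8_q(w)$ for regular $w$. Apply the claim with $d=8(\log_2D+2)+1=O(\log\log n)$. We get a product $T(w)$ of elementary steps which, for regular $w$, adds $\pi(k(w))$ to a fixed bit and does nothing else.

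Let $Q$ be the coordinate projection onto the states in which this bit equals $1$, and let $\#\Xi=2\Lambda$. Then $QT(w)(I-Q)$ has rank $\Lambda\pi(k(w))$. It is a product of $S$ affine matrices, where
$$S\le n^{1/8+o(1)},\qquad \log_2\Lambda\le n^{1/8+o(1)}.$$
Write $g=g'\Lambda+g''$ with $0\le g''<\Lambda$. By (4), a direct sum of $g'$ copies of one affine matrix has rank $K_1+g'\Lambda\pi(k(w))$ for regular $w$, with a constant $K_1\le2Sg$.

The indicator of $\{w:k(w)=k\}$ is $w_k\prod_{i>k}(1+w_i)$. By (4) with $m=1$, there is an affine matrix whose rank is $n-1$ plus this indicator. For each $k$, add to our direct sum $g''\pi(k)+n-k$ copies of that matrix. For regular $w$ the rank becomes
$$K_2+g\,\pi(k(w))-k(w),\qquad K_2\le2Sg+n^2(\Lambda+n)+n.$$
For large $n$ we have $K_2\le l$, and it remains to add an identity matrix of order $l-K_2$. ∎

**3.** We now define the subspace. Let $n_j$ be the power of $2^8$ with $j^3\le n_j<2^8j^3$, and put
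$$r_j=\lfloor2^{\sqrt j}\rfloor,\qquad N_j=2^{r_j},\qquad l_j=r_j-\log_2(n_j/2),\qquad g_j=r_{j+1}-r_j.$$
We have $n_j^{1/7}=O(j^{3/7})$ and $g_j/l_j=O(j^{-1/2})$. Hence Lemma 2 applies to $(n_j,l_j,g_j)$ for all $j\ge j_0$, and only these $j$ are used below. Take disjoint sets $I_j$ with $\#I_j=N_j$, and put $H_j=\ell_2(I_j\cup I_{j+1})$.

Fix $j$, and drop it from $n_j,l_j,g_j$. Let $L(w)$ be given by Lemma 2, and let $\Omega$ be the space $\mathbb F^R$ on which it acts. For each $w\ne0$ we define a linear surjection $\psi_w:\Omega\to V_w$ with
$$\dim V_w=l+g\,\pi(k(w))-k(w).$$
If $w$ is regular, $\psi_w=L(w)$ and $V_w\subset\Omega$ is its range. If $w$ is irregular, take any linear surjection onto a space of this dimension. One exists because each value of $k$ is attained by a regular element.

There are $(n/2)2^l=N_j$ pairs $(w,\alpha)$ with $\alpha\in V_w$ and $k(w)$ even. There are $(n/2)2^{l+g}=N_{j+1}$ such pairs with $k(w)$ odd. Identify the former with $I_j$ and the latter with $I_{j+1}$.

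By Lemma 1, Dvoretzky's theorem and Mazur's construction, $X$ contains a sequence of subspaces
$$Z_{j_0},\ Z'_{j_0},\ Z_{j_0+1},\ Z'_{j_0+1},\ \dots$$
which is a finite-dimensional decomposition of its closed span, with constant at most $2$. Here $Z_j$ is $2$-isomorphic to a space of functions on $\Omega\times G$ as in Lemma 1, and $Z_j'$ is $2$-isomorphic to $H_j$. We identify them with these spaces.

Write $\chi_w(y)=(-1)^{\langle w,y\rangle}$. Define $A_j:H_j\to Z_j$ on the unit vectors by
$$(A_je_{w,\alpha})(t,y)=2^{-k(w)/2}(-1)^{\langle\alpha,t\rangle}\chi_w(y)\quad\text{if $w$ is regular},$$
and $A_je_{w,\alpha}=0$ otherwise. Put $\|v\|_j=\|A_jv\|+|v|$ for $v\in H_j$.

Let $W$ be the space of finitely supported functions on $\bigcup I_j$, and let $R_j:W\to H_j$ be the restriction. Let $E_j$ be diagonal operators on $H_j$ whose entries are all independent random signs. Embed $W$ in $X$ by giving $h\in W$ the component $A_jE_jR_jh$ in $Z_j$ and the component $R_jh$ in $Z_j'$. The induced norm satisfies

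e) $\displaystyle C^{-1}\max_j\|E_jR_jh\|_j\le\|h\|\le C\sum_j\|E_jR_jh\|_j.$

Let $Y$ be the closure of $W$ in $X$.

**Theorem.** *Every Banach space $X$ that is not superreflexive has a closed subspace without the compact approximation property, and hence without the approximation property. If $p(X)=q(X)=2$, then $Y$ is such a subspace for almost every choice of the signs.*

**4.** *Proof.* By Szankowski's theorem, only the second assertion needs proof.

Fix $j$. For $\theta\in G$ and $\omega\in\Omega$, define a vector $x_j=x_j(\theta,\omega)\in H_j$ and a functional $f_j=f_j(\theta,\omega)$ on $H_j$ by
$$x_j=\sum_{w\ne0}(-1)^{k(w)}2^{-k(w)/2}\chi_w(\theta)\,e_{w,\psi_w\omega},\qquad f_j(v)=\sum_{w\ne0}2^{-k(w)/2}\chi_w(\theta)\,v(w,\psi_w\omega).$$
Note that $|x_j|=\sqrt n$. We establish four properties.

f) *For every operator $U$ on $H_j$, with diagonal entries $U_{ii}$,*
$$\mathbb E_{\theta,\omega}\,f_j(Ux_j)=\frac n2\Big(\frac1{N_j}\sum_{i\in I_j}U_{ii}-\frac1{N_{j+1}}\sum_{i\in I_{j+1}}U_{ii}\Big).$$

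Averaging over $\theta$ removes the terms involving two different $w$. Since $\psi_w\omega$ is uniformly distributed in $V_w$, the diagonal entry at $(w,\alpha)$ receives the coefficient $(-1)^{k(w)}2^{-k(w)}/\#V_w$. This is $2^{-l}=n/(2N_j)$ for even $k(w)$, and $-2^{-l-g}=-n/(2N_{j+1})$ for odd $k(w)$.

g) *For all $\theta,\omega$ and $v\in H_j$, we have $|f_j(v)|\le8\|v\|_j$.*

Since $L$ is affine, for fixed $\omega$ there are $\sigma_t=\pm1$ and $F_t\in G$ such that
$$(-1)^{\langle L(w)\omega,t\rangle}=\sigma_t\,\chi_w(F_t)\qquad(w\in G,\ t\in\Omega).\tag{6}$$
For regular $w$, it follows that
$$\mathbb E_t\,\sigma_t\,(A_je_{w,\alpha})(t,\theta+F_t)=2^{-k(w)/2}\chi_w(\theta)\,\mathbb E_t(-1)^{\langle\alpha+L(w)\omega,\,t\rangle}=f_j(e_{w,\alpha}).$$
So the regular $w$ contribute $\mathbb E_t\,\sigma_t(A_jv)(t,\theta+F_t)$ to $f_j(v)$. By a), this has modulus at most $8\|A_jv\|$. By c) and the Cauchy–Schwarz inequality, the irregular $w$ contribute at most $n^{-3/2}|v|$.

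h) *For all $\theta,\omega$, we have $\|x_j\|_j\le C\sqrt n$.*

Put $\eta_k=2^{-k}\sum_{k(w)=k}\chi_w$, and let $\eta_k'$ be the same sum restricted to irregular $w$. By (6),
$$(A_jx_j)(t,y)=\sigma_t\sum_{k=0}^{n-1}(-1)^k(\eta_k-\eta_k')(y+\theta+F_t).$$

The function $\eta_k$ is a Haar function: it equals $(-1)^{y_k}$ if $y_0=\dots=y_{k-1}=0$, and vanishes elsewhere. Hence, for $z\in G$, the sum $\sum_k(-1)^k\eta_k(y+z)$ has modulus at most $2$ and depends only on the first place where $y$ differs from $z$. It is therefore a step function with $n+1$ steps. By b), the $\eta_k$ together contribute at most $C\sqrt n$ to $\|A_jx_j\|$.

Each translate of $\eta'_k$ is constant on $2^{k+1}$ intervals. By Parseval's identity and c), the squares of these $2^{k+1}$ values have sum at most $2n^{-4}$. Order the values by decreasing modulus, and group together those in positions $2^e,\dots,2^{e+1}-1$. Such a group has at most $2^e$ members, each of modulus at most $\sqrt2\,n^{-2}2^{-e/2}$. By b), it contributes at most $Cn^{-2}$. There are at most $n+1$ groups for each $k$, so the $\eta_k'$ together contribute at most $C$. This proves h).

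i) *If $v\in H_j$ and $E$ is a diagonal operator of independent random signs, then $\mathbb E\|Ev\|_j\le Cn^{1/10}|v|$. Moreover, $\|e_i\|_j\le C$ for each unit vector $e_i$.*

Let $v_k$ be the part of $v$ with $k(w)=k$, and let $u_k=A_jEv_k$. Each row of $u_k$ is constant on $2^{k+1}$ intervals. Each value is a Rademacher sum of variance at most $2^{-k}|v_k|^2$. By b) and Khintchine's inequality,
$$(\mathbb E\|u_k\|^4)^{1/4}\le C|v_k|.$$
This includes the assertion about $e_i$. The $u_k$ are independent and symmetric, so type $5/3$ gives
$$\mathbb E\Big\|\sum_ku_k\Big\|\le C\Big(\sum_k|v_k|^{5/3}\Big)^{3/5}\le Cn^{1/10}|v|.$$

We now let $j$ vary, and regard $E_jx_j$ as an element of $W$. In the upper bound e) for its norm, only the terms with indices $j-1,j,j+1$ can be nonzero. The middle term is $\|x_j\|_j$, which is estimated by h). The other two are estimated by i), since $E_{j\pm1}$ is independent of $E_j$ and $n_{j\pm1}\le Cn_j$. Thus the expectation of $\|E_jx_j\|$ over the signs is at most $Cn_j^{3/5}$. Since $\sum n_j^{-2/5}\le\sum j^{-6/5}<\infty$, for almost every choice of the signs
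$$\sum_jn_j^{-1}\,\mathbb E_{\theta,\omega}\|E_jx_j\|<\infty.\tag{7}$$
Fix such a choice.

By e), the maps $R_j$ and the coordinate functionals $e_i'$ extend to $Y$, and the $e_i'$ are uniformly bounded. By e) and i), so are the vectors $e_i$. For a bounded operator $U$ on $Y$, put
$$\beta_j(U)=N_j^{-1}\sum_{i\in I_j}\langle e_i',Ue_i\rangle.$$
Conjugation by $E_j$ does not change diagonal entries, so f) gives
$$\beta_j(U)-\beta_{j+1}(U)=\frac2{n_j}\,\mathbb E_{\theta,\omega}\,f_j(E_jR_jUE_jx_j).$$
By e) and g), the functionals $f_j\circ E_jR_j$ have norm at most $C$ on $Y$. Hence, by (7), the limit $\beta(U)=\lim_j\beta_j(U)$ exists and has the form
$$\beta(U)=\sum_m\langle y_m',Uy_m\rangle,\qquad y_m\in Y,\quad y_m'\in Y^*,\quad\sum_m\|y_m'\|\,\|y_m\|<\infty.$$
Such a functional is continuous for the topology of uniform convergence on compact sets [2, §1.e].

Clearly $\beta(\mathrm{Id})=1$. The functionals $e_i'$ are bounded and tend to zero on $W$, so they tend to zero uniformly on compact subsets of $Y$. If $U$ is compact, it follows that $\langle e'_i,Ue_i\rangle\to0$, and so $\beta(U)=0$. Therefore the identity of $Y$ cannot be approximated by compact operators uniformly on compact sets. ∎

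**5.** A reflexive space with the approximation property has the metric approximation property (Grothendieck; see [2, §1.e]). Thus, *if every subspace of $X$ has the approximation property, then every subspace has the metric approximation property in every equivalent norm.* The theorem also shows that a space all of whose subspaces have bases is superreflexive. Applied to the space of Pisier and Xu, it yields a $C\log n$-Euclidean example of the kind asked for at the end of [6].

A small change in the construction gives one more result: *if $X$ is not superreflexive, then no separable space contains complemented copies of all the separable subspaces of $X$.* In particular, a separable space each of whose subspaces is isomorphic to a complemented one is superreflexive. Non-Hilbertian spaces with this property exist by [5].

When $p(X)<2$ or $q(X)>2$, this result is due to Cuellar Carrera [18]. In the remaining case we follow the argument of Johnson and Szankowski [19]. Replace $I_j$ by two disjoint copies $I_j^0,I_j^1$. Carry out the $j$-th step of the construction for each of the four sets $I_j^a\cup I_{j+1}^b$, with independent signs. At most twelve terms of e) are now nonzero on each test vector, so (7) remains true for all four families.

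For a sequence $\tau$ of zeros and ones, let $Y_\tau\subset Y$ be the closed span of the $e_i$ with $i\in\bigcup_jI_j^{\tau_j}$. Let $\beta_j^\tau$ be the normalized trace over $I_j^{\tau_j}$. There are numbers $\alpha_j$, independent of $\tau$, with $\sum\alpha_j<\infty$ and
$$|\beta^\tau_j(U)-\beta^\tau_{j+1}(U)|\le\alpha_j\|U\|\qquad\text{for all }U:Y_\tau\to Y.$$

Suppose that the identity of every $Y_\tau$ factors as $P_\tau J_\tau$ through one separable space. For some $K$, uncountably many $\tau$ satisfy $\|P_\tau\|,\|J_\tau\|\le K$. Choose $j$ with $K^2\sum_{i\ge j}\alpha_i<1/2$. By separability, two distinct such sequences $\tau,\tau'$ agree up to the index $j$ and have $J_\tau$ and $J_{\tau'}$ so close on $\ell_2(I_j^{\tau_j})$ that $U=P_{\tau'}J_\tau$ satisfies $|\beta^\tau_j(U)|>1/2$. But $\beta_i^\tau(U)=0$ at any index $i>j$ with $\tau_i\ne\tau_i'$, which is a contradiction.

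Our proof gives no estimate for the moduli of the equivalent norm. If all subspaces of $X$ have the approximation property, does $X$ admit, for every $\varepsilon>0$, an equivalent norm with modulus of convexity of power type $2+\varepsilon$? Does it admit one with modulus of smoothness of power type $2-\varepsilon$?
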